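\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[total={6.25truein,9truein},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
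\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nD}{\lVert D\rVert}
\newcommand{\nP}{\lVert P\rVert}
\newcommand{\pD}{{}^{\mathrm{p}}\!D}
\newcommand{\pH}{{}^{\mathrm{p}}\!H}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Equidistribution of Gross points along ideals of small norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x$ be a Gross point of rank $r$ and discriminant $D$ over $\F_q(t)$, and let $\eta>0$. We show that the translates of $x$ by the ideals, or by the prime ideals, of norm about $\nD^{\eta}$ equidistribute with a power saving, uniformly in $x$. Here $q$ is fixed and large in terms of $r$ and $\eta$, the characteristic exceeds $r$, and the CM field has no subfield of small discriminant. The Riemann hypothesis gives such a statement only for $\eta>1/2$. As an application, every CM Drinfeld module of large discriminant is joined to a lift of any given supersingular module by an isogeny of very small prime degree. The proof uses no $L$--function of an automorphic form. It rests on a Lefschetz theorem for families of parabolic bundles.
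\end{abstract}

\maketitle

\section{Introduction and statement of results}

The basic question of sparse equidistribution is how small a piece of a toric orbit of discriminant $D$ can be and still equidistribute. Michel and Venkatesh \cite[Conjecture 1]{MV} predicted, for orbits of subgroups of the class group, that any positive power of $|D|$ is enough. Building on work of Michel \cite{Mi}, El-Guindy, Masri, Papanikolas and Zeng \cite{EMPZ} proved equidistribution of Gross points over $k=\F_q(t)$ for subgroups of order at least $\nD^{1/4+\varepsilon}$. Their argument already uses the Riemann hypothesis in full. It also depends on a period formula that has no counterpart in rank greater than two.

We will prove a sparse equidistribution theorem for Gross points at an arbitrarily small exponent and in every rank. The pieces we consider are the short intervals of the class group: we fix one Gross point and translate it by the ideals, or the prime ideals, of norm about $\nD^\eta$. We show that \emph{every} such piece equidistributes once $q$ is large in terms of $\eta$; see Theorem \ref{main}. It follows that a subgroup of order $\nD^\eta$ has equidistributed orbits through almost all points of every short interval; see Theorem \ref{subgroups}.

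For Drinfeld modules this is a Chebotarev theorem for the Hilbert class field in a range where the Riemann hypothesis says nothing. The conjugates of one CM module by the Frobenius elements of very small primes have equidistributed supersingular reductions; see Theorem \ref{reduction}.

\subsection{Gross points of rank $r$ over $\F_q(t)$}
Fix $r\ge 2$. Throughout, $q$ is a power of a prime $p>r$. Put $A=\F_q[t]$ and $\lVert a\rVert=q^{\deg a}$.

Let $P\in A$ be monic and irreducible, let $B$ be a central division algebra of degree $r$ over $k$ which is split away from $P$ and $\infty$, and let $R\subset B$ be a maximal $A$-order. Write $\cS$ for the finite set of classes of left ideals of $R$. For $e\in\cS$ let $\Aut(e)$ be the unit group of the right order of an ideal in $e$. Let $\mu$ be the probability measure on $\cS$ with $\mu(e)$ proportional to $1/\#\Aut(e)$.

Let $K/k$ be an extension of degree $r$ which is totally ramified at $\infty$ and has a single prime above $P$. Let $\cO_K$ be the integral closure of $A$ in $K$, and let $D\in A$ be its discriminant. We denote by $\theta(K)$ the least degree of the discriminant of a field $K'$ with $k\subsetneq K'\subseteq K$. Thus $\theta(K)=\deg D$ if $r$ is prime.

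\begin{definition}
A \emph{Gross point} of discriminant $D$ is an isomorphism class $x$ of left ideals $I$ of $R$ equipped with an embedding of $\cO_K$ into the right order of $I$. For an ideal $\fa$ of $\cO_K$, the Gross point $x^{\fa}$ is given by $I\fa$. We write $x=e$ if $I$ lies in the class $e\in\cS$.
\end{definition}

This defines an action of $\Pic(\cO_K)$. For $r=2$ we recover the setting of \cite{EMPZ}, without the assumption that $D$ is irreducible.

We treat several primes at once. Given data $(P_j,R_j,\cS_j,\mu_j)$ and Gross points $x_j$ for the same field $K$, where $1\le j\le s$, we put
\[
P=P_1\cdots P_s,\qquad \cS=\prod_j\cS_j,\qquad \mu=\prod_j\mu_j,\qquad x^\fa=(x_1^\fa,\dots,x_s^\fa).
\]
The main case is $s=1$.

\subsection{Equidistribution along ideals of small norm}
Put $\deg\fa=\dim_{\F_q}\cO_K/\fa$. Let $\cA_d$ be the set of integral ideals of degree at most $d$, and $\cP_d$ the set of prime ideals of degree $d$. For a finite set $\cA$ of ideals or ideal classes, define the discrepancy
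\[
\dis(x,\cA):=\max_{e\in\cS}\left|\frac{\#\{\fa\in\cA: x^\fa=e\}}{\#\cA}-\mu(e)\right|.
\]

\begin{theorem}\label{main}
Fix $r\ge2$, $s\ge1$ and $0<\eta\le1$. There are positive constants $q_0$ and $\delta$ depending only on $r,s,\eta$, and $c_0$ depending only on $r,s$, with the following property. Suppose that $q\ge q_0$, that $P_1,\dots,P_s$ are distinct, and that
\[
\theta(K)\ge\eta\deg D,\qquad \eta\deg D\le d\le \deg D .
\]
Then for every $x$ we have
\[
\dis(x,\cA_d)\ll \nP^{c_0}\nD^{-\delta}\qquad\text{and}\qquad \dis(x,\cP_d)\ll \nP^{c_0}\nD^{-\delta},
\]
with implied constants depending only on $r,s,\eta$.
\end{theorem}

\begin{theorem}\label{subgroups}
Keep the assumptions of Theorem \ref{main}, and let $G<\Pic(\cO_K)$ be a subgroup. If $\#G\ge\nD^\eta$, then for every $x$,
\[
\frac1{\#\cP_d}\sum_{\fp\in\cP_d}\dis(x^\fp,G)\ll\nP^{c_0}\nD^{-\delta}.
\]
If moreover $[\Pic(\cO_K):G]\le\nD^\delta$, then $\dis(x,G)\ll\nP^{c_0}\nD^{-\delta}$ for every $x$.
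\end{theorem}

Both results will be deduced from the next theorem, in which the primes $P_j$ may be repeated.

\begin{theorem}\label{joint}
Let $q>s$ and $0\le d\le\deg D$. Whenever $j\ne j'$ and $P_j=P_{j'}$, assume that $R_j=R_{j'}$ and $x_{j'}=x_j^{\sigma_{jj'}}$, for classes $\sigma_{jj'}=\sigma_{j'j}^{-1}\in\Pic(\cO_K)$. Let $\theta$ be the minimum of $d$, of $\theta(K)$, and of the degrees of the integral ideals in the classes $\sigma_{jj'}$. Then for all $e\in\cS$,
\[
\#\{\fa\in\cA_d:x^\fa=e\}=\mu(e)\,\#\cA_d+O\bigl(c_0^{\deg D}\,\nP^{c_0}\,q^{d-c\theta}\bigr),
\]
where $c,c_0>0$ and the implied constant depend only on $r$ and $s$.
\end{theorem}

\begin{remark}
Expanding in class group characters and applying the Riemann hypothesis bounds the discrepancies in Theorem \ref{main} by $\nD^{1/4+\varepsilon}q^{-d/2}$. This is trivial unless $q^d$ exceeds the class number. To our knowledge Theorem \ref{main} is new already for $r=2$ and $s=1$. Its nearest classical relative is the work of Duke, Friedlander and Iwaniec \cite{DFI} on Weyl sums for quadratic roots, which concerns translates of the principal Heegner point. Note that $q_0$ depends on $\eta$. Note also that for small subgroups Theorem \ref{subgroups} treats almost all orbits in each interval, so it does not settle the conjecture of Michel and Venkatesh.
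\end{remark}

\begin{remark}
Earlier equidistribution theorems average over the whole class group or over a large subgroup. In rank two over function fields, see \cite{EMPZ} and Saettone \cite{Sae}. In higher rank over $\mathbb{Q}$, see Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} for cubic fields and the preprint \cite{OAI} for prime degree. For joint equidistribution in rank two over $\mathbb{Q}$, see \cite{Kh,ALMW,BBK,BBR,Ki}. Over $\F_q(t)$ with $q$ large, the mixing conjecture for rank two vector bundles was proved by Shende and Tsimerman \cite{ST} and Sawin \cite{Sa}. Theorem \ref{joint} is a form of the mixing and simultaneous equidistribution conjectures which holds on each short interval.
\end{remark}

\begin{remark}
As in \cite{ST}, we count points by proving that many top cohomology groups vanish and bounding the remaining Betti numbers exponentially. We first show that the map $\fa\mapsto x^\fa$ is smooth outside a set of codimension proportional to $\theta$. The use of such a bound goes back to Hooley and Katz \cite{Ho}. The map is not proper, so smoothness alone is not enough. We therefore use ample divisors, in the manner of Fulton and Lazarsfeld \cite{FL}, to move the problem to very unstable bundles. There it is solved by a spectral gap for Hecke functors. This last step is an elementary relative of Gaitsgory's theorem \cite{Ga} that Hecke functors are exact modulo degenerate sheaves.
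\end{remark}

\subsection{Supersingular reduction of CM Drinfeld modules}
Let $\phi$ be a Drinfeld $A$-module of rank $r$ over $\overline k$ with complex multiplication by $\cO_K$, that is, a Drinfeld $\cO_K$-module of rank one. Each integral ideal $\fa$ gives an isogeny $\phi_\fa:\phi\to\fa*\phi$ of degree $q^{\deg\fa}$. By Hayes \cite{Ha}, $\phi$ has a model with good reduction at any given finite place, and $\fp*\phi$ is isomorphic to the conjugate of $\phi$ by the Frobenius element of $\fp$ in the Hilbert class field of $K$.

Fix a place $\mathfrak{P}_j$ of $\overline k$ above each $P_j$. Since $K$ has a single prime above $P_j$, the reduction of $\phi$ at $\mathfrak{P}_j$ is supersingular.

\begin{theorem}\label{reduction}
Keep the assumptions of Theorem \ref{main}. There is a constant $c_1=c_1(r,s,\eta)$ such that the following holds if $\nD\ge\nP^{c_1}$. For every $\phi$ as above, and all supersingular Drinfeld modules $e_j$ of rank $r$ in characteristic $P_j$, there is a prime $\fp$ of $\cO_K$ of degree $\lceil\eta\deg D\rceil$ such that $\fp*\phi$ reduces to $e_j$ at $\mathfrak{P}_j$ for every $j$.
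\end{theorem}

\section{Deducing Theorem \ref{reduction} from Theorem \ref{main}}

Let $\overline\phi$ be the reduction of $\phi$ at $\mathfrak{P}_j$. By Gekeler \cite[Thm.~4.3]{Ge}, the ring $R_j=\End(\overline\phi)$ is a maximal order in a division algebra of the above type. Moreover, $I\mapsto I*\overline\phi$ is a bijection from $\cS_j$ to the set of isomorphism classes of supersingular modules. Here $I*\overline\phi$ is the target of the isogeny given by the monic right greatest common divisor of the elements of $I$. Reduction of endomorphisms embeds $\cO_K$ in $R_j$, and so makes the unit ideal a Gross point $x_j$.

In a model with good reduction the torsion points of $\phi$ are integral, so the monic twisted polynomial $\phi_\fa$ has integral coefficients. Its reduction is a right divisor of $\overline\phi_a$ for all $a\in\fa$. The greatest such divisor has degree $\deg\fa$, because $\overline\phi$ has rank one over $\cO_K$, so the two coincide. Hence $\fa*\phi$ reduces to $(R_j\fa)*\overline\phi$, which is the class of $x_j^\fa$. This is the argument of \cite[\S2]{EMPZ} for $r=2$.

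By Lemma \ref{basic}(ii) below, $\mu(e)\ge\nP^{-O(1)}$ for all $e\in\cS$. For $c_1$ large, Theorem \ref{main} with $d=\lceil\eta\deg D\rceil$ gives $\dis(x,\cP_d)<\mu(e)$. So $x^\fp=e$ for some $\fp\in\cP_d$. \qed

\section{Gross points and parabolic bundles}

Until the end of \S\ref{count} we work in the setting of Theorem \ref{joint}, and implied constants depend only on $r$ and $s$. Put $\kappa=\overline{\F}_q$ and $F=\kappa(t)$. Let $\pi:C\to\PP^1$ be the cover with function field $K$, and let $\infty_K$ be its point at infinity. The genus $g$ of $C$ satisfies $2g=\deg D-r+1$. Let $\Sigma_j\subset\PP^1(\kappa)$ consist of $\infty$ and the roots of $P_j$. Put $\Sigma=\bigcup\Sigma_j$ and $\nu=\#\Sigma$, so that $q^\nu\le\nP^2$. Since $q>s$, we may fix a point $o\in\PP^1(\F_q)$ outside $\Sigma$. The \emph{exponents} of a vector bundle $\bigoplus\cO(a_i)$ on $\PP^1$ are the integers $a_1\ge a_2\ge\cdots$.

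Fix $j$. Extend $R_j$ to a sheaf $\cR_j$ of maximal orders on $\PP^1$, and let $\Bun_j$ be the stack over $\F_q$ of locally free left $\cR_j$-modules of rank one. The algebra is a division algebra at $\infty$. Hence the extensions of a left ideal across $\infty$ form a chain whose degrees go in steps of $r$, and each is stable under every endomorphism that is integral at $\infty$. It follows that the $\F_q$-points of $\Bun_j$ of any one degree correspond to the classes $e\in\cS_j$, with automorphism groups $\Aut(e)$. It also follows that $x_j$ extends to an $(\cR_j,\pi_*\cO_C)$-bimodule $\cJ_j$ with $\deg\cJ_j=\deg\cR_j$.

Put $\cB=\prod_j\Bun_j$ and $Y=\Sym^dC$, and define
\[
\rho:Y\longrightarrow\cB,\qquad \Delta\longmapsto(\cJ_j(-\Delta))_j .
\]
The points of $Y(\F_q)$ are the divisors $\operatorname{div}\fa+(d-\deg\fa)\infty_K$ with $\fa\in\cA_d$, and $\rho$ sends such a divisor to the class of $x^\fa$.

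Over $\kappa$ there is a standard description of $\Bun_j$ (compare \cite{LRS}). By Tsen's theorem the algebra splits over $F$. The order $\cR_j$ becomes an Iwahori order at the points of $\Sigma_j$ and stays maximal elsewhere. Thus $\cR_{j,\kappa}^{\mathrm{op}}$ is the sheaf of endomorphisms of a \emph{parabolic bundle} $\mathcal{E}_j$, by which we mean a bundle of rank $r$ with a full flag at each point of $\Sigma_j$. Shifting the chain of lattices at $\infty$, we arrange that $\deg\mathcal{E}_j=0$. The functor $\cI\mapsto E=\mathcal{E}_j\otimes_{\cR_j}\cI$ identifies $\Bun_{j,\kappa}$ with the stack of parabolic bundles. In particular $\cB$ is smooth, of pure dimension $O(\nu)$.

The bundle $E_j^0$ attached to $\cJ_j$ has degree zero and carries an action of $\pi_*\cO_C$. So $E^0_j=\pi_*L_j$ for a line bundle $L_j$ on $C_\kappa$, and $\cJ_j(-\Delta)$ corresponds to $\pi_*L_j(-\Delta)$.

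Let $E^-\subset E^+$ be parabolic bundles whose quotient is a two-dimensional vector space at $o$. The intermediate bundles form a family $\PP^1\to\Bun_j$, which we call a \emph{Hecke line}. Fixing points in the other factors gives a Hecke line $w:\PP^1\to\cB$ in the $j$th factor.

\begin{lemma}\label{basic}
\textup{(i)} If $\cI\in\Bun_j(\F_q)$, then the exponents of the associated bundle $E$ differ from one another by $O(\nu)$. The same holds for $\cI$, viewed as a bundle of rank $r^2$.

\textup{(ii)} We have $\#\cS_j\le q^{O(\nu)}$, and $\#\Aut(e)\le q^r$ for $e\in\cS_j$.

\textup{(iii)} Any two points of $\Bun_j(\F_q)$ of equal degree are joined by a chain of at most $\#\cS_j$ Hecke lines defined over $\F_q$, meeting at $\F_q$-points.
\end{lemma}

\begin{proof}
The ring $\End(\cI)$ is a finite subring of a division algebra of degree $r$, hence a field of degree at most $r$ over $\F_q$. Its extension to $\kappa$ contains $\Hom(E,E(-\Sigma_j))$, whose dimension is at least $a_1-a_r-\nu+1$. This proves (i) for $E$, and in particular for $\mathcal{E}_j$. The bundle $\cI_\kappa$ lies between $\mathcal{E}_j^\vee\otimes E(-\Sigma_j)$ and $\mathcal{E}_j^\vee\otimes E$, which gives the rest of (i).

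By (i), a module $\cI$ of the same degree as $\cR_j$ contains $\cR_j(-n)$ for some fixed $n=O(\nu)$. The colength is $O(\nu)$, and there are $q^{O(\nu)}$ such overlattices. This gives (ii).

Reduced norms are surjective, globally and on local units, and $\Pic(\PP^1)=\mathbb{Z}$. So strong approximation for the norm one group \cite{Pr} shows that two points of equal degree are isomorphic away from $o$. They then differ by a pair of lattices of equal volume in $k_o^r$. Such lattices are joined by steps with elementary divisors $(1,0,\dots,0,-1)$, and each step lies on a Hecke line. A shortest chain visits no class twice.
\end{proof}

\section{Bounding the singular locus}

In this section we work over $\kappa$ and prove the following.

\begin{proposition}\label{smooth}
There is $c_2=c_2(r,s)>0$ such that $\rho$ is smooth outside a closed subset of $Y$ of codimension at least $c_2\theta-\nu$.
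\end{proposition}

The \emph{height} $\hgt M$ of a subspace $M\subset F^n$ is the degree of the corresponding map from $\PP^1$ to the Grassmannian. A subspace of height at most $H$ has a basis of polynomial vectors of degree at most $H$. By Cramer's rule, subspaces obtained from such bases by boundedly many products, spans and solutions of linear systems have height $O(H)$. In a bundle with exponents $O(h)$ and generic fibre $F^n$, the subbundle with generic fibre $M$ has degree $-\hgt M+O(h)$.

We need two lemmas. The first explains the definition of $\theta$.

\begin{lemma}\label{intertwiner}
Let $u:E^0_j\to E^0_{j'}(n)$ be nonzero and $\pi_*\cO_C$-linear. If $j=j'$, assume that $u$ is not a scalar in $F$. Then $\theta\ll n+\nu$.
\end{lemma}

\begin{proof}
Suppose that $j=j'$. Then $u$ is an element of $K\kappa\setminus F$ given by a matrix of polynomials of degree $O(n+\nu)$. So the discriminant of $F(u)$ has degree $O(n+\nu)$. The extension $K\kappa/F$ is totally and tamely ramified at $\infty$, so it has at most one intermediate field of each degree. Therefore $F(u)$ descends to a subfield of $K$, and $\theta(K)\ll n+\nu$.

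Suppose that $j\ne j'$ and $P_j=P_{j'}$. Then $L_{j'}\otimes L_j^{-1}$ is the line bundle of degree zero attached to $\sigma_{jj'}$. Its twist by $rn\,\infty_K$ has a nonzero section over $\kappa$, hence over $\F_q$. So one of the classes $\sigma_{jj'}^{\pm1}$ contains an integral ideal of degree at most $rn$.

Finally suppose that $P_j\neq P_{j'}$. The generic endomorphism algebras of $E_j^0$ and $E^0_{j'}$ are obtained by extension of constants from those of $\cJ_j$ and $\cJ_{j'}$, which are not isomorphic. So the isomorphism $\Ad u$ is not fixed by the Frobenius $\mathrm{Fr}$ of $\kappa/\F_q$. The automorphism $\alpha=(\Ad u)^{-1}\circ\mathrm{Fr}(\Ad u)$ is thus nontrivial, and it fixes $K\kappa$. By the Skolem--Noether theorem, $\alpha=\Ad z$ with $z\in K\kappa\setminus F$. The poles of $(\Ad u)^{\pm1}$ are bounded by $\operatorname{div}(\det u)+\Sigma$, which has degree $rn+\nu$. The line $Fz$ is the solution space of the equations $\alpha(a)z=za$, so it has height $O(n+\nu)$. We conclude by the first case.
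\end{proof}

\begin{lemma}\label{lie}
Let $\Omega$ be a field of characteristic $p>r$. Let $M\subset\mathfrak{gl}_r(\Omega)^s$ be a Lie subalgebra on which the $s$ traces agree, and which contains a tuple $\ee$ of idempotents of rank one. If the $s$ standard representations $V_j$ of $M$ are irreducible and pairwise non-isomorphic, then $M\supset\mathfrak{sl}_r(\Omega)^s$.
\end{lemma}

\begin{proof}
First let $s=1$ and $V=V_1$. Call a matrix $a$ a \emph{row} if $a=\ee a(1-\ee)$, and $b$ a \emph{column} if $b=(1-\ee)b\ee$. These form the eigenspaces of $\operatorname{ad}\ee$ for the eigenvalues $1$ and $-1$. Since $p$ is odd, $M$ is the sum of its intersections with the three eigenspaces. Let $v$ span $\ee V$. The span of $v$ and the vectors $bv$, for columns $b\in M$, is stable under $M$. So it equals $V$, and $M$ contains all columns. Dually it contains all rows. With $\ee$ these generate $\mathfrak{gl}_r$.

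Next let $s=2$. Both projections are onto, and their kernels are ideals of the simple algebra $\mathfrak{sl}_r$. If a kernel is nonzero we are done. Otherwise $M$ is the graph of an isomorphism $\alpha$, which preserves the idempotents and hence rows and columns. For a row $a$ and a column $b$ we have $[[a,b],a]=2\tr(ab)a$. So $\tr(\alpha(a)\alpha(b))=\tr(ab)$. The map $V_1\to V_2$ given by $v_1\mapsto v_2$ and $bv_1\mapsto\alpha(b)v_2$ therefore commutes with $\ee$, rows and columns. This makes $V_1\cong V_2$, a contradiction.

For general $s$, the algebra $[M,M]\subset\mathfrak{sl}_r^s$ surjects onto each pair of factors. By Goursat's lemma it is the whole product.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Let $Z_0\subset C^d$ be an irreducible component of the preimage of the non-smooth locus, and put $h=\codim Z_0+\nu$. We must show that $\theta\ll h$. As $\theta\le d$, we may assume that $d/h$ exceeds a large constant.

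Let $Z\subset Z_0$ be irreducible and locally closed, with function field $\Omega$. Its generic point gives $Q_1,\dots,Q_d\in C(\Omega)$. Put $t_i=\pi(Q_i)$ and $\Delta=\sum Q_i$. Call $i$ \emph{good} if $t_i$ is nonconstant and different from all the other $t_{i'}$. The $t_i$ generate a field of transcendence degree $\dim Z$, so all but $2\codim Z$ indices are good. For good $i$, evaluation at $t_i$ embeds $F$ in $\Omega$, and we write $M_i=M\otimes_F\Omega$ for the resulting base change of an $F$-space $M$.

Suppose that an object over $\Omega$ is specified by $n$ elements of $\Omega$. To \emph{freeze} it means to replace $Z$ by a component of a general fibre of the corresponding rational map to $\mathbb{A}^n$. The object is then defined over $\kappa$, earlier identities persist, and $\codim Z$ grows by at most $n$.

\smallskip
\emph{Step 1: a linear relation among idempotents.} Over $\kappa(Z_0)$ the bundle $\pi_*L_j(-\Delta)$ has slope $-d/r$. If $a$ is one of its exponents, then $\Delta$ lies in the divisor of a nonzero section of $L_j\otimes\pi^*\cO(-a)$. Such a section determines the $Q_i$ up to finitely many choices. So by Lemma \ref{basic}(i),
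\[
d-h\le h^0(E^0_j(-a))\le r\max(-a,0)+O(\nu).
\]
Hence all exponents are $-d/r+O(h)$. After shrinking $Z_0$ to an open subset, we obtain constant split bundles $E_j$ and a family of injections
\[
\gamma=(\gamma_j),\qquad \gamma_j:E_j\to E_j^0,\qquad \gamma_j(E_j)=\pi_*L_j(-\Delta).
\]
Let $V_j=F^r$ be the generic fibre of $E_j$. The bundle $\cG=\bigoplus_j\mathcal{E}nd(E_j)$ has exponents $O(h)$ and generic fibre $\mathfrak{gl}_r(F)^s$.

For good $i$, let $\mathbf{1}_i$ be the idempotent belonging to $Q_i$ in the completion of $\pi_*\cO_C$ at $t_i$, and put
\[
\ee_i=(\gamma^{-1}\mathbf{1}_i\gamma)(t_i)\in\mathfrak{gl}_r(\Omega)^s .
\]
Its $j$th component is an idempotent of rank one with image $\ker\gamma_j(t_i)$. The image of $\gamma_j(t_i)$ is the hyperplane of vectors vanishing at $Q_i$.

By Serre duality, a cotangent vector to $\cB$ is a tuple $(\psi_j\,dt)$ of matrix-valued differentials with at most simple poles on $\Sigma$ and nilpotent residues. Each $\tr\psi_j\,dt$ is holomorphic on $\PP^1$, hence zero. Moving $Q_i$ deforms the bundles by the class of the principal part $\pm\ee_i/(t-t_i)$. Since $\rho$ is not smooth, there is therefore a nonzero $\psi=(\psi_j)$ such that $\ee_i$ is orthogonal to $\psi(t_i)$ under the trace form, for all good $i$. As $\psi$ lies in a space of dimension $O(h)$, we may freeze it. Put
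\[
M^0=\Bigl\{m\in\mathfrak{gl}_r(F)^s:\ \sum_j\tr(\psi_jm_j)=0,\ \ \tr m_1=\dots=\tr m_s\Bigr\}.
\]
Then $\hgt M^0=O(h)$, we have $\ee_i\in M^0_i$ for good $i$, and $M^0\not\supset\mathfrak{sl}_r(F)^s$.

\smallskip
\emph{Step 2: a minimal subspace.} Call a pair $(Z,M)$ \emph{$H$-admissible} if $\codim Z\le H$, if $\hgt M\le H$, and if the set $I$ of good indices with $\ee_i\in M_i$ omits at most $H$ indices. Let $\Gamma=\Gamma(r,s)$ be a large constant. Start from Step 1 and lower the dimension of $M$ as long as possible. We find an $H$-admissible pair with $M\subset M^0$ and $h\le H\ll\Gamma^{sr^2}h$ such that
\begin{equation}\label{minimal}
\text{no pair $(Z',M')$ with $Z'\subset Z$ and $M'\subsetneq M$ is $\Gamma H$-admissible.}
\end{equation}
From now on implied constants are independent of $\Gamma$. It suffices to prove $\theta\ll H$, and we may assume that $d/H$ is large. Let $\cM\subset\cG$ be the subbundle with generic fibre $M$.

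\smallskip
\emph{Step 3: differentiation.} Consider the $\kappa$-derivations $\partial$ of $\Omega$ which do not move $Q_i$ for $i\notin I$. They form an $\Omega$-space of dimension at least $d-2H$, and each is determined by the values $\partial t_i$ for $i\in I$. Put $\partial t=0$ and $\xi=\gamma^{-1}\partial\gamma$. This is a rational section of $\cG$. It is regular away from the $t_i$ with $i\in I$, because there the image of $\gamma$ does not move to first order.

Near $t_i$, with $i\in I$, each $E_j^0$ has a frame adapted to $\mathbf{1}_i$ whose entries are separably algebraic over $F$, and so are killed by $\partial$. In this frame $\gamma_j$ is $\operatorname{diag}(t-t_i,1,\dots,1)$ times an invertible matrix. Hence $\xi$ has at most a simple pole at $t_i$, and
\begin{equation}\label{derivative}
\operatorname{Res}_{t_i}\xi=-(\partial t_i)\,\ee_i,\qquad\qquad \partial\ee_i=[\ee_i,\xi(t_i)]\quad\text{if }\partial t_i=0 .
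\end{equation}
In particular the image of $\xi$ in $\cG/\cM$ has no poles. This quotient has degree $O(H)$ and exponents at least $-O(H)$, so $h^0(\cG/\cM)=O(H)$. Thus the derivations for which $\xi$ is a rational section of $\cM$ form a space $\mathcal{T}$ of dimension $d-O(H)$.

Let $\Xi\cong\mathcal{T}$ be the space of the corresponding $\xi$. For $I'\subset I$, let $\cM(I')$ be the bundle of sections of $\cM$ which are allowed simple poles at the $t_i$, $i\in I'$, with residues in $\Omega\ee_i$. Since $h^0(\cM(I))\le d+O(H)$, the space $\Xi$ has codimension $O(H)$ in $H^0(\cM(I))$.

\smallskip
\emph{Step 4: $M$ is a Lie algebra.} We claim that for all but $O(H)$ indices $i\in I$, every element of $M_i$ is the value at $t_i$ of some $\xi\in\Xi$ which is regular there.

Suppose this fails on a set $J$ of $n$ indices, where $n$ is a large constant multiple of $H$. Put $\cN=\cM(I\setminus J)$. If all exponents of $\cN$ were at least $n-1$, then $H^0(\cN)$ would surject onto $\bigoplus_{i\in J}M_i$. But $\Xi\cap H^0(\cN)$ has codimension $O(H)$ and its image has codimension at least $n$, which is impossible. So $\cN$ has a quotient line bundle of degree less than $n$. Its kernel meets $\cM$ in a subbundle $\cM'$ of corank one, and its degree is
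\[
\deg(\cM/\cM')+\#\{i\in I\setminus J:\ \ee_i\notin\cM'_{t_i}\}.
\]
The first term is at least $-O(H)$, so both terms are $O(H)$. Thus $\cM'$ has height $O(H)$ and contains all but $O(H)$ of the $\ee_i$. Freezing $\cM'$ contradicts \eqref{minimal} if $\Gamma$ is large. This proves the claim.

If $\partial t_i=0$, then $\partial$ kills the coefficients of the equations defining $M_i$, so $\partial\ee_i\in M_i$. By \eqref{derivative} and the claim, $[\ee_i,M_i]\subset M_i$ for all but $O(H)$ indices. The space $M'=\{m\in M:[m,M]\subset M\}$ has height $O(H)$, and its formation commutes with field extension. So $(Z,M')$ is $O(H)$-admissible, and \eqref{minimal} gives $M'=M$.

\smallskip
\emph{Step 5: each $V_j$ is a semisimple $M$-module.} Suppose not. The associative algebra generated by $M$ in $\End(V_j)$ then has a nonzero radical $\mathfrak{r}$. As $p>r$, the radical is the kernel of the trace form. So $W=\mathfrak{r}V_j$ is a nonzero proper submodule of height $O(H)$.

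Choose a nonzero polynomial vector $v\in W$ of degree $O(H)$. It is a section of $E_j(a)$ for some $a=d/r+O(H)$. Then $v^0=\gamma_jv$ is a section of $E^0_j(a)$, a bundle with exponents $d/r+O(H)$. As a section of $L_j\otimes\pi^*\cO(a)$ it vanishes on $\Delta$.

For $\partial\in\mathcal{T}$, the section $\partial v^0=\gamma_j\xi v$ lies in the proper subbundle of $E_j^0(a)$ spanned by $\gamma_jW$. The sections of that subbundle form a space of dimension at most $(r-1)d/r+O(H)$. So $\partial v^0=0$ on a subspace of $\mathcal{T}$ of dimension at least $d/r-O(H)$. Differentiating $v^0(Q_i)=0$ shows that such a derivation kills $t_i$ whenever $Q_i$ is a simple zero of $v^0$. Hence $v^0$ has multiple zeros at $n=\lfloor d/3r\rfloor$ or more of the good points $Q_i$.

Now $H^1(E^0_j(a-2n))=0$. So double zeros at $n$ given unramified points with distinct images impose $2n$ independent conditions. Letting the points vary, we see that $v^0$ lies in a constructible set over $\kappa$ of dimension at most $d-n+O(H)$. Since $v^0$ determines the $Q_i$ up to finitely many choices, $\dim Z\le d-n+O(H)$. This is false for $d/H$ large.

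\smallskip
\emph{Step 6: conclusion.} Suppose that $\End_M(V_j)=F$ and $\Hom_M(V_j,V_{j'})=0$ for all $j\ne j'$. By Step 5 the $V_j$ are then absolutely irreducible and pairwise non-isomorphic. Lemma \ref{lie}, applied to $M_i$ for some $i\in I$, gives $M\supset\mathfrak{sl}_r(F)^s$. This contradicts $M\subset M^0$.

So there is a nonzero $M$-linear map $u:V_j\to V_{j'}$, not a scalar if $j=j'$. We may take its entries to be polynomials of degree $O(H)$. For $i\in I$ the matrix $u(t_i)$ commutes with $\ee_i$, so it maps $\ker\gamma_j(t_i)$ into $\ker\gamma_{j'}(t_i)$. Therefore $\gamma_{j'}u\gamma_j^{-1}$ is regular at $t_i$, and there it maps the image of $\gamma_j(t_i)$ into that of $\gamma_{j'}(t_i)$. Its other poles have total degree $O(H)$. Clearing them by a scalar gives
\[
u^0:E_j^0\to E^0_{j'}(n),\qquad n=O(H).
\]
Freeze $u^0$. Some $Q_i$ with $i\in I$ remains nonconstant, and so lies over the generic point of $C$. Thus $\pi^*u^0$ maps the kernel of $\pi^*E^0_j\to L_j$ into the corresponding kernel for $j'$. It therefore induces a map $L_j\to L_{j'}\otimes\pi^*\cO(n)$, whose direct image is $u^0$. Lemma \ref{intertwiner} now gives $\theta\ll H$.
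\end{proof}

\section{Hecke functors and unstable bundles}

We continue to work over $\kappa$. We use locally bounded constructible $\overline{\mathbb{Q}}_\ell$-complexes, where $\ell\ne p$. All functors are derived, and Tate twists are omitted. The perverse $t$-structure is normalized so that a local system on a smooth stack of dimension $n$ lies in perverse degree $n$. We need the following facts from \cite[\S\S4.1--4.2]{BBD}; see \cite{LO} for stacks.

\begin{itemize}
\item[(P1)] Let $f$ be representable and of finite type, with fibres of dimension at most $n$. Then $f_*\pD^{\ge a}\subset\pD^{\ge a-n}$. If $f$ is smooth of relative dimension $n$, then $f^*[n]$ is $t$-exact.
\item[(P2)] Suppose moreover that $f$ is smooth and surjective with connected fibres. Then every perverse subobject of $f^*\cM[n]$ is again of that form. For perverse $\cG$, the map $f^*\pH^{-n}(f_*\cG)[n]\to\cG$ is injective.
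\item[(P3)] On a smooth stack of dimension $n$, the objects of $\pD^{\ge a}$ have stalks in degrees $\ge a-n$.
\item[(P4)] Let $Z$ be projective, let $Z'$ be the zero locus of a section of an ample line bundle, and let $\cF\in\pD^{\ge a}(Z)$. Then $\cF|_{Z'}\in\pD^{\ge a-1}$, and $H^i(Z,\cF)\to H^i(Z',\cF)$ is injective for $i<a$. This is Artin's vanishing theorem for the affine variety $Z\setminus Z'$.
\end{itemize}

From now on Hecke lines are taken in the first factor. Fix one defined over $\F_q$, and let $w:\Gm\to\cB$ be its restriction to $\Gm$. Let $\cL$ be the quadratic Kummer sheaf on $\Gm$. By Lemma \ref{basic}(i), the points in the image of $w$ have automorphism groups of dimension $O(\nu)$. So the fibres of $w$ have dimension $O(\nu)$.

\begin{proposition}\label{decay}
Let $1\le b<r$. At any point of $\cB$ whose first bundle has exponents with $a_b-a_{b+1}\ge n$, the stalk of $w_*\cL$ vanishes in degrees less than $n/2-O(\nu)$.
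\end{proposition}

Let $\mathcal{H}$ classify points of $\cB$ together with a modification $E\subset E'\subset E(o)$ of the first bundle, with $\dim E'/E=b$. Let $f,f':\mathcal{H}\to\cB$ record $E$ and $E'$. Both are Grassmannian bundles of relative dimension $N=b(r-b)$. Put $T=f_*f'^*$.

Let $\cC$ be the class of complexes on $\cB$ whose pullback to every Hecke line has constant cohomology sheaves. It is triangulated, because $\PP^1$ is simply connected. We say that $\cK$ has \emph{mean zero} if $\Hom(\cM,\cK)=0$ for all $\cM\in\cC$. Since $H^*(\Gm,\cL)=0$, adjunction shows that $w_*\cL$ has mean zero. By (P1) it lies in $\pD^{\ge-O(\nu)}$.

\begin{lemma}\label{gap}
If $\cK\in\pD^{\ge a}$ has mean zero, then $T\cK$ has mean zero and lies in $\pD^{\ge a+1}$.
\end{lemma}

\begin{proof}
Every Hecke line lifts through $f$ to a line in a fibre of $f'$: choose $E^+\subset E'\subset E^-(o)$ with $\dim E'/E^-=b+1$. The same holds with $f$ and $f'$ exchanged. Therefore
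\begin{equation}\label{descent}
f^*\cM\cong f'^*\cM'\quad\Longrightarrow\quad\cM,\cM'\in\cC .
\end{equation}

Next, a sheaf on a Grassmannian which is constant on all lines is constant. To see this, pull it back to a Bott--Samelson variety. This is a tower of $\PP^1$-bundles with sections, whose fibres map to lines or points, so the pullback is constant by induction and proper base change. The map to the Grassmannian is proper and surjective with connected fibres, so the original sheaf is constant too.

Let $\cM\in\cC$ be a sheaf. Lines in the fibres of $f'$ give Hecke lines, so $f^*\cM$ is constant on these fibres. Thus $f^*\cM\cong f'^*\cM'$ for a sheaf $\cM'$, which lies in $\cC$ by \eqref{descent}. Hence $f'_*f^*\cM=\cM'\otimes f'_*\overline{\mathbb{Q}}_\ell$ lies in $\cC$. By d\'evissage, the left adjoint $f'_*f^*[2N]$ of $T$ preserves $\cC$. So $T\cK$ has mean zero.

By (P1) we have $T\cK\in\pD^{\ge a}$. Put $\cM=\pH^a(T\cK)$. By (P2), $f^*\cM[N]$ is a subobject of $f'^*\pH^a(\cK)[N]$, and hence is a pullback under $f'$. So $\cM\in\cC$ by \eqref{descent}. The truncation map $\cM[-a]\to T\cK$ must then vanish, which forces $\cM=0$.
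\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Let $\cB_n$ be the set of points with $a_b-a_{b+1}\ge n$. Let $\beta(n)$ be the supremum of the integers $\beta$ such that, for all $a$, every $\cK\in\pD^{\ge a}$ of mean zero has stalks on $\cB_n$ in degrees $\ge a+\beta$. The function $\beta$ is nondecreasing, and $\beta(n)\ge-\dim\cB$ by (P3). It suffices to prove that
\begin{equation}\label{recursion}
\beta(n+1)\ge\beta(n-1)+1\qquad(n\ge\nu).
\end{equation}

Take a point of $\cB_{n+1}$. Write its first bundle as $E_*=E_+(o)\oplus E_-$, where $E_+(o)$ carries the $b$ largest exponents. Then $E=E_+\oplus E_-$ gives a point of $\cB_n$. The fibre of $f$ above $E$ is the Grassmannian $\mathrm{Gr}$ of $b$-planes in $E(o)/E$. It maps into $\cB_{n-1}$, and it contains $E_*$ as the plane $\Pi=E_+(o)/E_+$.

Stratify $\mathrm{Gr}\setminus\{\Pi\}$ by the dimension $i<b$ of the intersection with $\Pi$. Each stratum is fibred over a product of two Grassmannians, with affine spaces of dimension $(b-i)^2>0$ as fibres. These fibres are the orbits of the vector group $\Hom(E_{-,o},E_{+,o})$, which acts on them by translations. The elements of $\Hom(E_-,E_+(-\Sigma))$ give automorphisms of the parabolic bundle $E$, and they surject linearly onto that vector group because $n\ge\nu$. So the map to $\cB$ is constant on each affine fibre, and so are the cohomology sheaves of $\cK$. It follows that
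\[
H^i_c(\mathrm{Gr}\setminus\{\Pi\},\cK)=0\qquad\text{for } i<a+\beta(n-1)+2 .
\]
On the other hand, $H^*(\mathrm{Gr},\cK)$ is the stalk of $T\cK$ at $E$. By Lemma \ref{gap} it vanishes in degrees less than $a+1+\beta(n)$. The exact sequence
\[
H^i(\mathrm{Gr},\cK)\longrightarrow H^i(\cK_{E_*})\longrightarrow H^{i+1}_c(\mathrm{Gr}\setminus\{\Pi\},\cK)
\]
now gives \eqref{recursion}.
\end{proof}

\section{A Lefschetz theorem}

Let $U=Y\times_\cB\Gm$ be the fibre product of $\rho$ and $w$. It is a scheme of finite type over $\F_q$. We also write $\cL$ for the pullback of $\cL$ to $U$.

\begin{proposition}\label{vanishing}
There is $c=c(r,s)>0$ such that $H^i_c(U_\kappa,\cL)=0$ for $i>2d-2c\theta+O(\nu)$.
\end{proposition}

\begin{proof}
Put $m=\lfloor c_2\theta\rfloor-\nu$. Decreasing $c_2$, we may assume that $m\le\min(d/2,g)$. The fibres of $U\to Y$ have dimension $O(\nu)$, so there is nothing to prove unless $m\ge2r$.

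Let $Y^\circ$ be the smooth locus of $\rho$ and $U^\circ$ its preimage. By Proposition \ref{smooth}, the complement of $U^\circ$ has dimension at most $d-m+O(\nu)$. The scheme $U^\circ$ is smooth of pure dimension $d+1-\dim\cB=d+O(\nu)$. By excision and Poincar\'e duality, it suffices to show that
\begin{equation}\label{low}
H^i(U^\circ_\kappa,\cL)=0\qquad\text{for }i<m/(4r^2)-O(\nu).
\end{equation}
Let $\cF$ be the direct image of $\cL$ under $U^\circ\to Y$, so that the group in \eqref{low} is $H^i(Y,\cF)$. By (P1) we have $\cF\in\pD^{\ge d-O(\nu)}$. By smooth base change, $\cF|_{Y^\circ}=\rho^*w_*\cL$.

\smallskip
\emph{Removing the singular locus.} By the theorems of Clifford and Riemann--Roch, the fibres of $Y\to\Pic^dC$ have dimension at most $\max(d/2,d-g)\le d-m$. A general hypersurface section of large degree contains no positive-dimensional component of any fibre. Indeed, containing a given curve imposes a number of conditions that grows with the degree. After $d-m+1$ such sections we reach a closed subscheme $Y'\subset Y^\circ$ which is finite over $\Pic^dC$. By (P4),
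\[
\cF|_{Y'}\in\pD^{\ge m-O(\nu)},\qquad H^i(Y,\cF)\hookrightarrow H^i(Y',\cF)\quad\text{for }i<m-O(\nu).
\]

\smallskip
\emph{Moving to unstable bundles.} Choose $a\in\mathbb{Z}$ so that the line bundles $L_\Delta=L_1(-\Delta)\otimes\pi^*\cO(-a)$ have degree $g-m'$, with $m/2-r<m'\le m/2$. Fix distinct points $z_1,\dots,z_{g+m'}\in C(\kappa)$, and put
\[
Y''=\Bigl\{(\Delta,\Delta'):\ \Delta\in Y',\ \ \Delta'\in\bigl|L_\Delta\bigl(\textstyle\sum z_i\bigr)\bigr|\Bigr\}.
\]
The linear systems have degree $2g$. So $Y''$ is a $\PP^g$-bundle over $Y'$, and it is finite over $\Sym^{2g}C$. Pullback to $Y''$ is injective on cohomology, and it places $\cF$ in $\pD^{\ge m+g-O(\nu)}$.

Each condition $z_i\in\Delta'$ defines an ample divisor on $\Sym^{2g}C$, as one sees by pulling back to $C^{2g}$. Imposing all $g+m'$ conditions cuts out
\[
Y'''=\{(\Delta,\Delta''):\ \Delta\in Y',\ \Delta''\in|L_\Delta|\}.
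\]
By (P4), the group $H^i(Y,\cF)$ injects into $H^i(Y''',\cF)$ for $i<m/2-O(\nu)$.

At a point of $Y'''$, the bundle $E=\pi_*L_1(-\Delta)$ has $H^0(E(-a))\ne0$ and $\chi(E(-a))=1-m'$. So its exponents satisfy $a_1\ge a$ and $a_r\le a-m'/r$. Some gap $a_b-a_{b+1}$ is therefore at least $m'/r^2$. By Proposition \ref{decay}, the stalks of $\cF$ on $Y'''$ vanish in degrees less than $m/(4r^2)-O(\nu)$. So does $H^*(Y''',\cF)$, and \eqref{low} follows.
\end{proof}

\section{Proof of Theorem \ref{joint}}\label{count}

We take the Hecke line in the component of $\cB$ containing $\rho(Y)$, and write $\lambda$ for its coordinate. Let $\chi_n$ be the quadratic character of $\F_{q^n}$, and put
\[
S_n=\sum_{U(\F_{q^n})}\chi_n(\lambda),\qquad N=\deg D+\nu .
\]

\begin{lemma}\label{betti}
There are $e^{O(N)}$ complex numbers $\alpha_i$, and signs, such that $S_n=\sum_i\pm\alpha_i^n$ for all $n\ge1$.
\end{lemma}

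\begin{proof}
We use a theorem of Katz \cite[Thm.~12]{Ka}. If a closed subscheme of $\mathbb{A}^a$ over a finite field is defined by $b$ equations of degree at most $l$, then the sum of its compactly supported Betti numbers is at most $3(l+2)^{a+b}$.

Let $(\cI_j)$ be the modules classified by $w(\lambda)$. Only $\cI_1$ depends on $\lambda$, and it lies between fixed modules $\cI^-\subset\cI^+$. A point of $U$ consists of $\lambda$, a divisor $\Delta$, and injective $\cR_j$-linear maps $\gamma_j:\cI_j\to\cJ_j$ with image $\cJ_j(-\Delta)$. Split $\pi_*\cO_C$ and all the fixed modules into line bundles. Their exponents are $O(N)$, by Riemann--Roch and Lemma \ref{basic}(i). So the structure maps and the $\gamma_j$ are matrices of polynomials of degree $O(N)$. Here we record $\gamma_1$ by its restriction to $\cI^-$. That this restriction extends to $\cI_1$ is expressed by equations of degree two in $\lambda$ and the coefficients. The same is true of the condition that a section of $\cI^+$ lie in $\cI_1$.

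The finite part of $\Delta$ is an ideal, which has a unique basis $h_1,\dots,h_r$ over $\F_{q^n}[t]$ in Hermite normal form. Fix the degrees of the diagonal entries, in one of at most $(d+1)^r$ ways. This also fixes the multiplicity of $\infty_K$. The remaining conditions are these:
\begin{enumerate}
\item the span of the $h_i$ is stable under a basis of $\cO_K$;
\item over $\mathbb{A}^1$, the product of each basis vector of $\cJ_j$ with each $h_i$ lies in the image of $\gamma_j$;
\item at $\infty$, the image of $\gamma_j$ is the prescribed lattice.
\end{enumerate}
Comparing degrees shows that these force $\gamma_j(\cI_j)=\cJ_j(-\Delta)$. Conditions (1) and (2) assert the existence of uniquely determined polynomial vectors. By Cramer's rule these have degree $O(N)$, and we adjoin their coefficients as unknowns. Condition (3) consists of linear equations and the nonvanishing of a determinant of size $r^2$. We adjoin the inverses of these determinants and of $\lambda$.

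Thus, for all $n$ at once, $U(\F_{q^n})$ is the disjoint union of the solution sets of at most $(d+1)^r$ systems of $O(N)$ equations of degree $O(1)$ in $O(N)$ unknowns. The sum $S_n$ is the number of solutions after adjoining $y^2=\lambda$, minus the number before. The trace formula and Katz's bound finish the proof.
\end{proof}

The trace formula on $U$, together with Proposition \ref{vanishing} and Deligne's theorem \cite{De}, gives a second expression $S_n=\sum\pm\beta_i^n$. In it $|\beta_i|\le q^{d-c\theta+O(\nu)}$. After cancelling equal terms of opposite sign, the two expressions agree term by term. Hence
\[
|S_1|\le\mathcal{X}:=e^{O(N)}q^{d-c\theta+O(\nu)} .
\]

For $e\in\cS$, the number of $\F_q$-points in the fibre of $\rho$ over $e$ is
\[
n(e)=\#\Aut(e)\cdot\#\{\fa\in\cA_d:x^\fa=e\}.
\]
Write $n(\lambda)$ for its value at the point $\lambda$ of our Hecke line. Applying the bound for $S_1$ with each coordinate $\lambda-a$ gives
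\[
\Bigl|\sum_{\lambda\in\F_q}\chi_1(\lambda-a)\,n(\lambda)\Bigr|\le\mathcal{X}\qquad(a\in\F_q).
\]
The sum $\sum_a\chi_1(\lambda-a)\chi_1(\lambda'-a)$ equals $q-1$ if $\lambda=\lambda'$ and $-1$ otherwise. So each $n(\lambda)$ is within $\mathcal{X}$ of the mean of $n$ on $\F_q$. Any two rational points of the line are finite in a suitable coordinate, so their values differ by at most $2\mathcal{X}$.

The same argument applies in every factor. By Lemma \ref{basic}(ii) and (iii), we get $|n(e)-n(e')|\le q^{O(\nu)}\mathcal{X}$ for all $e,e'\in\cS$. Average over $e'$ with respect to $\mu$, and divide by $\#\Aut(e)$. Since $\sum_{e'}n(e')/\#\Aut(e')=\#\cA_d$, this gives
\[
\bigl|\#\{\fa\in\cA_d:x^\fa=e\}-\mu(e)\,\#\cA_d\bigr|\le q^{O(\nu)}\mathcal{X}.
\]
As $q^\nu\le\nP^2$, the theorem follows. \qed

\section{Proofs of Theorems \ref{main} and \ref{subgroups}}

Let $c\le1$ be a constant for which Theorem \ref{joint} holds with both $s$ and $2s$ factors, and let $\varepsilon>0$ be small in terms of $c\eta$. We write $X\lesssim X'$ for $X\ll_{r,s,\eta}\nP^{O(1)}\nD^{O(\varepsilon)}X'$, where the constants in the exponents depend only on $r$ and $s$. Take $q_0$ so large that $c_0^{\deg D}\le\nD^\varepsilon$. Then $\#\cS$, bounded powers of $q$, and bounded powers of $\deg D$ are all $\lesssim1$.

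Comparing the zeta function of $\cO_K$ with the $r$th power of that of $A$ gives $\#\cA_n\le(n+1)^rq^n$. By Weil's theorem, $d\,\#\cP_d=q^d+O((g+1)q^{d/2})$. As $g\le d/\eta$, we get $\#\cA_d\ge\#\cP_d\ge q^d/2d$ for $q_0$ large.

Fix $e\in\cS$ and put $f=\mathbf{1}_e-\mu(e)$. Let $d/3\le n\le d$. For every $x$, Theorem \ref{joint} gives
\begin{equation}\label{typeI}
\Bigl|\sum_{\fa\in\cA_n}f(x^\fa)\Bigr|+\Bigl|\sum_{\deg\fa=n}f(x^\fa)\Bigr|\lesssim q^n\nD^{-c\eta/3}.
\end{equation}
With $n=d$ this proves the first bound of Theorem \ref{main}.

Next we show that for any function $\beta$ on $\Pic(\cO_K)$,
\begin{equation}\label{variance}
\sum_{\fa\in\cA_n}\Bigl|\sum_\sigma\beta(\sigma)f(x^{\sigma\fa})\Bigr|^2\lesssim q^n\Bigl(\nD^{-c\eta/12}\lVert\beta\rVert_1^2+\nD^{\eta/12}\lVert\beta\rVert_1\lVert\beta\rVert_\infty\Bigr).
\end{equation}
Expand the square as a sum over pairs $(\sigma,\tau)$. Call a pair \emph{close} if $\sigma\tau^{-1}$ or its inverse contains an integral ideal of degree less than $\eta\deg D/12$. Each $\sigma$ is close to $\lesssim\nD^{\eta/12}$ classes $\tau$, and we bound these terms trivially. For the other pairs we apply Theorem \ref{joint} to the $2s$ Gross points $(x^\sigma,x^\tau)$. The main term vanishes because $f$ has mean zero. This gives \eqref{variance}.

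Now let $n+m=d$ with $n,m\ge d/3$, and let $|\alpha_\fa|,|\beta_\fb|\le1$. Let $\beta(\sigma)$ be the sum of the $\beta_\fb$ over the ideals of degree $m$ in the class $\sigma$. These ideals lie in one linear system on $C$. Since $m\le2g+r-1$, the theorems of Clifford and Riemann--Roch give $\lVert\beta\rVert_\infty\lesssim q^{m/2}\le q^m\nD^{-\eta/6}$. Also $\lVert\beta\rVert_1\lesssim q^m$. By Cauchy's inequality and \eqref{variance},
\begin{equation}\label{typeII}
\Bigl|\sum_{\deg\fa=n}\ \sum_{\deg\fb=m}\alpha_\fa\beta_\fb f(x^{\fa\fb})\Bigr|\lesssim q^d\nD^{-c\eta/24}.
\end{equation}

Let $\Lambda$ and $\mu_K$ be the von Mangoldt and M\"obius functions of $\cO_K$, normalized so that $\Lambda*1=\deg$. Let the superscripts $\flat$ and $\sharp$ denote restriction to ideals of degree $\le d/3$ and $>d/3$. Vaughan's identity reads
\[
\Lambda=\Lambda^\flat+\mu_K^\flat*\deg-\mu_K^\flat*\Lambda^\flat*1+\mu_K^\sharp*(\Lambda^\sharp*1).
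\]
Multiply by $f(x^\fa)$ and sum over $\deg\fa=d$. The first term contributes nothing. In the second and third terms the last variable has degree at least $d/3$. We fix the other variables, absorb them into $x$, and use \eqref{typeI}. To the fourth term we apply \eqref{typeII}, noting that $0\le\Lambda^\sharp*1\le d$. Proper prime powers contribute $\lesssim q^{d/2}$. Hence
\[
\Bigl|\sum_{\fp\in\cP_d}f(x^\fp)\Bigr|\lesssim q^d\nD^{-c\eta/24},
\]
which completes the proof of Theorem \ref{main}.

Finally, let $\#G\ge\nD^\eta$, and put $u(x)=(\#G)^{-1}\sum_{\sigma\in G}f(x^\sigma)$. Taking $n=d$ and $\beta=\mathbf{1}_G/\#G$ in \eqref{variance} gives
\begin{equation}\label{local}
\sum_{\fa\in\cA_d}|u(x^\fa)|^2\lesssim q^d\nD^{-c\eta/12}.
\end{equation}
Restrict the sum to $\cP_d$, apply Cauchy's inequality, and sum over $e\in\cS$. This proves the first assertion of Theorem \ref{subgroups}. For the second, average \eqref{local} over all translates of $x$. The mean square of $u$ on the orbit $\Pic(\cO_K)\cdot x$ is then $\lesssim\nD^{-c\eta/12}$. Since $u$ is invariant under $G$,
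\[
|u(x)|^2\lesssim[\Pic(\cO_K):G]\,\nD^{-c\eta/12}.
\]
Both theorems therefore hold with $\delta=c\eta/50$. \qed

\end{document}
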